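# Variation bounds for curved simplex Hilbert transforms in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the curved simplex Hilbert transform $\mathrm{p.v.}\int\prod_{j=1}^n f_j(x+t^je_j)\,dt/t$ maps $L^{p_1}(\mathbb R^n)\times\dots\times L^{p_n}(\mathbb R^n)$ to $L^r(\mathbb R^n)$ for every $n$, all $1<p_j<\infty$ with $1/r=\sum 1/p_j\le1$, and in a range of $r<1$. The same bounds hold for the pointwise $\rho$-variation of its truncations, $\rho>2$, and for arbitrary commuting flows. On the line we obtain variational and maximally modulated forms of the theorems of Hu–Lie and Guo–Li–Zhan for all $r>1/2$. The main new ingredient is a bound for the dyadic twisted paraproduct in every dimension and for all $1<p_j<\infty$.

## 1. Introduction

Throughout, $1/r=\sum_j1/p_j$, and $e_1,\dots,e_n$ is the standard basis of $\mathbb R^n$.

### 1.1. Previous results

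Hu and Lie [HL1] proved that
$$\mathrm{p.v.}\int f_1(x-t)f_2(x+t^2)f_3(x+t^3)\,\frac{dt}t$$
is bounded into $L^r(\mathbb R)$ for $1<p_1,p_3<\infty$, $1<p_2\le\infty$ and $r\ge1$. They later reached $r>1/2$ [HL2].

Guo, Li and Zhan [GLZ] treated the $n$-linear operator on the line along monomials of distinct degrees, for every $n$, $1<p_j<\infty$ and $r>1/2$. They also showed that the threshold $1/2$ cannot be lowered in general.

Bounds for the *curved simplex Hilbert transform*
$$\mathcal T_n(\mathbf f)(x)=\mathrm{p.v.}\int\prod_{j=1}^nf_j(x+t^je_j)\,\frac{dt}t,\qquad x\in\mathbb R^n,$$
are stronger, since each one implies the corresponding bound on the line. The known cases are:

- $n=2$, with $1<p_j<\infty$ and $1\le r<2$, by Christ, Durcik and Roos [CDR];
- $n=3$, with $1<p_j<4$ and $1<r<4/3$, by Durcik, Fraccaroli and Roos [DFR].

As explained in [DFR], the obstruction for $n\ge4$ is the $n$-dimensional twisted paraproduct, for which no bound was known. For $n=2$ that paraproduct was known to be bounded for $r<2$, by Kovač [K] and Bernicot [Be].

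### 1.2. New results

For numbers $Z_{a,b}$ indexed by pairs $a<b$ in an ordered set, put
$$[Z]_\rho=\sup_{a_0<\dots<a_L}\Big(\sum_{l=1}^L|Z_{a_{l-1},a_l}|^\rho\Big)^{1/\rho}.$$
For a one-parameter family we take $Z_{a,b}=Z_b-Z_a$.

Let $n\ge2$, and let $d_1,\dots,d_n$ be distinct positive integers. Let $(T_j^s)_{s\in\mathbb R}$, $1\le j\le n$, be commuting, jointly measurable, measure-preserving flows on a $\sigma$-finite space $\Omega$. For $0<a<b<\infty$ define
$$H_{a,b}(\mathbf f)(x)=\int_{a<|t|\le b}\prod_{j=1}^nf_j\big(T_j^{\,t^{d_j}}x\big)\frac{dt}t .$$
Call $T_i,T_j$ *parallel* if there is $c\neq0$ with $T_j^s=T_i^{cs}$ for all $s$. Put $\tau_{ij}=1$ in that case and $\tau_{ij}=2/3$ otherwise. Let
$$\mathcal P=\operatorname{conv}\{0,\ e_j,\ \tau_{ij}(e_i+e_j):\ i\ne j\}\subset\mathbb R^n .$$

**Theorem 1.** If $\rho>2$ and $(1/p_1,\dots,1/p_n)$ lies in the interior of $\mathcal P$, then
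$$\big\|[H(\mathbf f)]_\rho\big\|_r\le C\prod_j\|f_j\|_{p_j},$$
where $C$ depends only on $\rho$, the $d_j$ and the $p_j$. In particular, $\sup_{a<b}|H_{a,b}(\mathbf f)|$ obeys the same bound, and $H_{a,b}(\mathbf f)$ converges almost everywhere and in $L^r$ as $a\to0$, $b\to\infty$.

**Corollary 2 (simplex transform).** The conclusion of Theorem 1 holds for all commuting flows whenever $1<p_j<\infty$, $r>3/4$, and $1/r+1/p_j<2$ for every $j$. In particular, $\mathcal T_n$ is bounded for every $n$ whenever $1<p_j<\infty$ and $r\ge1$.

**Corollary 3 (the line).** Let $c_j\ne0$, and let $\Lambda$ be a finite, possibly empty, set of positive integers disjoint from $\{d_1,\dots,d_n\}$. For $\lambda\in\mathbb R^\Lambda$ put
$$H^\lambda_{a,b}(\mathbf f)(x)=\int_{a<|t|\le b}\prod_{j=1}^nf_j(x+c_jt^{d_j})\,\exp\Big(i\sum_{l\in\Lambda}\lambda_lt^l\Big)\frac{dt}t .$$
For $\rho>2$, $1<p_j<\infty$ and $r>1/2$, we have, uniformly in the $c_j$,
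$$\Big\|\sup_\lambda\,[H^\lambda(\mathbf f)]_\rho\Big\|_{L^r(\mathbb R)}\lesssim\prod_j\|f_j\|_{p_j}.$$

Corollary 2 gives the first bounds for $\mathcal T_n$ with $n\ge4$ and enlarges the known ranges for $n=2,3$. Corollary 3 adds pointwise variation and a supremum over modulations to the singular integral bounds of [HL1, HL2, GLZ], in the whole range of [GLZ]. We do not treat infinite exponents, such as the endpoint $p_2=\infty$ of [HL1].

These results rest on the following theorem. Write $\Delta Z_k=Z_{k+1}-Z_k$ for a sequence of numbers, functions or operators. Thus $\Delta E_k(\cdot)$ always means the operator $E_{k+1}-E_k$ applied to the argument. On $\mathbb R^n$, let $E^j_k$ average in $x_j$ over dyadic intervals of length $2^{-d_jk}$.

**Theorem 4 (twisted paraproduct).** Let $d_1,\dots,d_n$ be positive integers, not necessarily distinct. For integers $a<b$ put
$$\Pi_{a,b}(\mathbf f)=\sum_{a\le k<b}(\Delta E^1_kf_1)\prod_{j=2}^nE^j_kf_j .$$
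Then $\|[\Pi(\mathbf f)]_\rho\|_r\lesssim\prod_j\|f_j\|_{p_j}$ for all $\rho>2$ and all $1<p_j<\infty$.

### 1.3. Method and quoted results

We regard $\Pi_{a,b}$ as a rough integral in the sense of Lyons [Ly]. This reduces Theorem 4 to a variation bound for a bilinear iterated sum. Such bounds are known for classical paraproducts [DMT] and for martingales with a common filtration [KZ], but here the filtrations differ. A chaining argument gives the bound provided the bilinear twisted paraproduct maps into $L^r$ for large $r$, which is outside the known range.

Section 2 proves that missing estimate. We realize the key quantity as the derivative of a holomorphic function, bound the function on the real axis by an energy identity, and apply Bernstein's inequality. Sections 4 and 5 deduce Theorem 1, following the general strategy of [CDR, DFR].

We use the following smoothing inequality of Kosz, Mirek, Peluse, Wan and Wright [KMPWW, Theorem 6.1], in the scale-free form recorded in [BK, §2].

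**(S)** Let $n\ge2$ and let the $d_j$ be distinct positive integers. There is $c>0$ such that, if $\lambda\ge1$ and $\widehat{g_i}$ vanishes on $\{|\xi_i|\le\lambda\}$ for some $i$, then
$$\Big\|\int_0^1\prod_jg_j(x+t^{d_j}e_j)\,dt\Big\|_{L^1(\mathbb R^n)}\lesssim\lambda^{-c}\prod_j\|g_j\|_n .$$

We also use Littlewood–Paley theory, the inequalities of Doob, Burkholder and Fefferman–Stein, and two interpolation theorems. Both theorems allow $r<1$; see [G, §7.2] and [GM].

- *Marcinkiewicz.* Restricted weak type bounds for a bi-sublinear operator on an open set of $(1/p,1/q)$, with $1/r=1/p+1/q$, imply strong bounds on that set.
- *Multilinear Riesz–Thorin.* We apply this also to pointwise norms of multilinear expressions, which are linearized by a measurable choice of norming functional.

Other quoted results are stated where they are used.

## 2. The bilinear twisted paraproduct for large exponents

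Fix positive integers $d,d',N$. On $[0,1)^2$, let $E_k$ average in $x$ over dyadic intervals of length $2^{-dk}$, and let $F_k$ average in $y$ over dyadic intervals of length $2^{-d'k}$. Sums in $k$ run over $0\le k<N$, and no constant depends on $N$. Put
$$\Pi(f,g)=\sum_k(\Delta E_kf)(F_kg),\qquad S_1f=\Big(\sum_k|\Delta E_kf|^2\Big)^{1/2},\qquad S_2g=\Big(\sum_k|\Delta F_kg|^2\Big)^{1/2}.$$

A *cell* of generation $k$ is a dyadic rectangle of size $2^{-dk}\times2^{-d'k}$. In an integral over a cell $Q$, the letter $k$ denotes its generation. We write $\langle\cdot\rangle_Q$ for the average over $Q$.

A *tree* $\mathcal T$ is a set of cells of generation less than $N$ that has a largest member $Q_{\mathcal T}$ and contains every cell lying between a member and $Q_{\mathcal T}$. Its *leaves* are the children of members that are not themselves members. The leaves partition $Q_{\mathcal T}$.

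### 2.1. Telescoping

The first lemma uses the telescoping method of Kovač [K]. Part (a) is essentially his.

**Lemma 2.1.** Let $g,h$ be bounded and real.

(a) For every tree,
$$\sum_{Q\in\mathcal T}\int_Q|\Delta E_k(hF_kg)|^2\lesssim|Q_{\mathcal T}|\,\max_{Q\in\mathcal T}\langle g^2\rangle_Q\,\max_{Q\in\mathcal T}\langle h^2\rangle_Q .$$

(b) Suppose $|g|,|h|\le K$ and $1\le w\le K$. Let $u_k$ be complex functions with $|u_k|\le1$ and $E_ku_k=u_k$. Then
$$\sum_k\Big\|\Delta E_k\Big(h\,\frac{F_k(gu_k)}{F_kw}\Big)\Big\|_2^2\lesssim K^8 .$$

*Proof.* Let $\kappa_k(x,x')\ge0$ be the kernel of $E_k$, and put
$$\Gamma^g_k(x,x',y)=F_k[g(x,\cdot)g(x',\cdot)](y).$$
For a cell $Q=I\times J$, let $\int_{(Q)}$ denote integration over $(x,x',y)\in I\times I\times J$.

Suppose $m=F_km$ is bounded and real, $u=E_ku$, and $|u|\le1$. On $Q$ the function $u$ depends only on $y$, and $m$ only on $x$. Moreover, $\Delta E_k$ is an orthogonal projection on $L^2(I)$ with kernel $\Delta\kappa_k$. Jensen's inequality therefore gives
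$$\begin{aligned}\int_Q|\Delta E_k(h\,m\,F_k(gu))|^2&\le\frac1{|J|}\int_J\int_J\big\|\Delta E_k[h(\cdot,y)m(\cdot,y)g(\cdot,y')]\big\|_{L^2(I)}^2\,dy'dy\\&=\int_{(Q)}\Delta\kappa_k\,\Gamma^g_k\,\Gamma^h_k\,m(x,y)m(x',y).\end{aligned}\tag{2.1}$$
In particular, the last integral is nonnegative for all $g,h$.

Let $\Gamma_k=\Gamma^g_k+\Gamma^h_k$ and $\mathcal B(Q)=\int_{(Q)}\kappa_k\Gamma_k^2$. By Cauchy–Schwarz, $0\le\mathcal B(Q)\le|Q|\langle g^2+h^2\rangle_Q^2$. Since $\Gamma_k$ is a martingale in $y$,
$$\sum_{Q'\text{ child of }Q}\mathcal B(Q')-\mathcal B(Q)=\int_{(Q)}\Delta\kappa_k\,\Gamma_k^2+\int_{(Q)}\kappa_{k+1}(\Delta\Gamma_k)^2 .\tag{2.2}$$
Expand $\Gamma_k^2$ and apply (2.1) with $m=u=1$ to each term. This shows that the first integral on the right is at least $2\int_Q|\Delta E_k(hF_kg)|^2$.

For (a), normalize both maxima to $1$ and sum (2.2) over $\mathcal T$. The left side telescopes to at most the sum of $\mathcal B$ over the leaves, which is $O(|Q_{\mathcal T}|)$.

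For (b), first take $h=0$ in (2.2) and sum over all cells. This gives
$$\sum_k\iiint\kappa_{k+1}(\Delta\Gamma^g_k)^2\le\|g\|_\infty^4,\tag{2.3}$$
and the same holds for $h$. Define
$$Z_k=\big(\Gamma^g_k,\ \Gamma^h_k,\ F_kw(x,y),\ F_kw(x',y)\big),\qquad\phi(z)=\frac{z_1z_2}{z_3z_4},\qquad\Phi_k(x,x')=\int\phi(Z_k)\,dy .$$
By (2.1) with $m=1/F_kw$, the sum in (b) is at most
$$\sum_k\iint\Delta\kappa_k\,\Phi_k=\iint(\kappa_N\Phi_N-\kappa_0\Phi_0)-\sum_k\iint\kappa_{k+1}\Delta\Phi_k .$$
The sequence $Z_k$ is a martingale in $y$ with values in the box $[-K^2,K^2]^2\times[1,K]^2$. On this box $\phi$ and its second derivatives are $O(K^4)$. The linear term in Taylor's formula integrates to zero, so
$$|\Delta\Phi_k|\lesssim K^4\int|\Delta Z_k|^2\,dy.$$
Now (b) follows from (2.3) and $\sum_k\|\Delta F_kw\|_2^2\le K^2$. ∎

### 2.2. From a polynomial loss to a logarithmic loss

**Proposition 2.2.** Let $f,g$ be real with $|f|,|g|\le1$. Let $K\ge2$, $1\le h\le K$ and $1<s<\infty$. Then
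$$\Big|\int\Pi(f,g)\,h\Big|\lesssim_s\|h\|_s\log K .$$

*Proof.* Let $\mathcal H=L^2(h\,dx\,dy)$, with inner product $\langle\cdot,\cdot\rangle_{\mathcal H}$. Define
$$A_kv=\frac{E_k(hv)}{E_kh},\qquad B_kv=\frac{F_k(hv)}{F_kh}.$$
These are conditional expectations for the measure $h\,dx\,dy$. They are contractions on $L^\infty$ and orthogonal projections on $\mathcal H$, with the same ranges as $E_k$ and $F_k$ respectively.

Put $X_k=E_kf$ and $Y_k=F_kg$. For complex $|z|<1$ and $0\le k\le N$ define
$$v_k=\sum_{m\ge0}(z^2B_kA_k)^mY_k,\qquad u_k=zA_kv_k .$$
These functions solve
$$u_k=zA_kv_k,\qquad v_k=Y_k+zB_ku_k .\tag{2.4}$$
For $|z|\le1/2$ we have $|v_k|\le4/3$ and $|u_k|\le2/3$. The map
$$\Psi(z)=\big(z(\Delta A_k)v_k\big)_{0\le k<N}\in\mathcal H^N$$
is holomorphic in the unit disc, and $\Psi'(0)=((\Delta A_k)Y_k)_k$.

*Step 1: a crude bound for complex $|z|\le1/2$.* For every bounded $v$,
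$$(\Delta A_k)v=\frac{\Delta E_k(hv)-(A_kv)\,\Delta E_kh}{E_{k+1}h},$$
and the denominator is at least $1$. By (2.4),
$$hv_k=hF_kg+z\,h\,\frac{F_k(hu_k)}{F_kh}.$$
Lemma 2.1(b) applies to both terms. Also $\sum_k\|\Delta E_kh\|_2^2\le K^2$ and $\|\cdot\|_{\mathcal H}^2\le K\|\cdot\|_2^2$. Hence
$$\|\Psi(z)\|\lesssim K^5\qquad(|z|\le1/2).\tag{2.5}$$

*Step 2: a good bound for real $|z|\le1/2$.* All functions are now real. Put
$$q(u,v)=\|u\|_{\mathcal H}^2+\|v\|_{\mathcal H}^2-2z\langle u,v\rangle_{\mathcal H},\qquad J_k(u,v)=2\langle Y_k,v\rangle_{\mathcal H}-q(u,v).$$
Then $q(u,v)\ge\frac12(\|u\|_{\mathcal H}^2+\|v\|_{\mathcal H}^2)$.

Equations (2.4) say that $w_k=(u_k,v_k)$ is the critical point of the quadratic functional $J_k$ on $\operatorname{ran}A_k\times\operatorname{ran}B_k$. These subspaces increase with $k$. Therefore, as in the usual Galerkin orthogonality,
$$q(\Delta w_k)=J_{k+1}(w_{k+1})-J_{k+1}(w_k)=J_{k+1}(w_{k+1})-J_k(w_k)-2\langle\Delta Y_k,v_k\rangle_{\mathcal H}.$$
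We have $|J_k(w_k)|\lesssim\|h\|_1$. Since $F_kv_k=v_k$,
$$\langle\Delta Y_k,v_k\rangle_{\mathcal H}=\int v_k\,(\Delta F_kg)(\Delta F_kh).$$
Summing in $k$ and using Burkholder's inequality gives
$$\sum_kq(\Delta w_k)\lesssim\|h\|_1+\|S_2g\|_{s'}\|S_2h\|_s\lesssim\|h\|_s .$$
Finally, $z(\Delta A_k)v_k=\Delta u_k-zA_{k+1}\Delta v_k$. Hence
$$\|\Psi(z)\|\lesssim\|h\|_s^{1/2}\qquad(-1/2\le z\le1/2).\tag{2.6}$$

*Step 3: the derivative at zero.* Let $P$ be the Taylor polynomial of $\Psi$ at $0$ of degree $m=\lceil5\log_2K\rceil$. By (2.5) and Cauchy's estimates, $\|\Psi-P\|\lesssim K^52^{-m}\le1$ on $|z|\le1/4$. Since $\|h\|_s\ge1$, (2.6) gives $\|P\|\lesssim\|h\|_s^{1/2}$ on $[-1/4,1/4]$.

Bernstein's inequality states that $|p'(0)|\le m\sup_{[-1,1]}|p|$ for a scalar polynomial $p$ of degree at most $m$. Applying it to $\langle P(\cdot/4),\xi\rangle$ for unit vectors $\xi$, we obtain
$$\|\Psi'(0)\|\lesssim\|h\|_s^{1/2}\log K .\tag{2.7}$$

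*Step 4: conclusion.* Since $A_{k+1}\Delta X_k=\Delta X_k$,
$$\int\Pi(f,g)h=\sum_k\langle\Delta X_k,(\Delta A_k)Y_k\rangle_{\mathcal H}+\sum_k\langle\Delta X_k,A_kY_k\rangle_{\mathcal H}.$$
The first sum is bounded by $(\int(S_1f)^2h)^{1/2}\|\Psi'(0)\|\lesssim\|h\|_s\log K$. The second equals $\sum_k\int(A_kY_k)(\Delta E_kf)(\Delta E_kh)$, so it is bounded by $\int S_1f\,S_1h\lesssim\|h\|_s$. ∎

For a set $G$ of positive measure, apply the proposition with $h=1+|G|^{-1}\mathbf 1_G$ and with $h=1$, and subtract. Taking $s$ close to $1$, we get, for every $\varepsilon>0$,
$$\Big|\int_G\Pi(f,g)\Big|\lesssim_\varepsilon|G|^{1-\varepsilon}\qquad(|f|,|g|\le1).\tag{2.8}$$

### 2.3. Summing over trees

**Proposition 2.3.** If $2<p,q<\infty$ and $1/r=1/p+1/q$, then $\|\Pi(f,g)\|_r\lesssim\|f\|_p\|g\|_q$.

*Proof.* Put $(\alpha_1,\alpha_2,\alpha_3)=(1/p,1/q,1-1/r)$. By Marcinkiewicz interpolation it suffices to prove, for $f_i=\mathbf 1_{G_i}$, that
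$$\Big|\int\Pi(f_1,f_2)f_3\Big|\lesssim\prod_i|G_i|^{\alpha_i}.$$
For a tree $\mathcal T$ let
$$I_{\mathcal T}=\sum_{Q\in\mathcal T}\int_Q(\Delta E_kf_1)(F_kf_2)f_3,\qquad\delta_i=\max_{Q\in\mathcal T}\langle f_i\rangle_Q .$$
We claim that
$$|I_{\mathcal T}|\lesssim|Q_{\mathcal T}|\min\big\{(\delta_1\delta_2\delta_3)^{1/2},\ \delta_3^{1-\varepsilon}\big\}.$$

For the first bound, write each summand as $\int_Q(\Delta E_kf_1)\,\Delta E_k(f_3F_kf_2)$, and apply Cauchy–Schwarz and Lemma 2.1(a).

For the second, rescale $Q_{\mathcal T}$ to the unit square and put $\tilde f=\sum_{Q\in\mathcal T}\mathbf 1_Q\Delta E_{k(Q)}f_1$, where $k(Q)$ is the generation of $Q$. This sum telescopes at each point, so $|\tilde f|\le1$. Moreover $I_{\mathcal T}=\int_{G_3}\Pi(\tilde f,f_2)$, so (2.8) applies.

Choose $\theta$ with
$$\max(\alpha_1,\alpha_2)<\theta/2<\min(1/2,\ \alpha_1+\alpha_2).$$
The geometric mean of the two bounds, with weights $\theta$ and $1-\theta$, gives $|I_{\mathcal T}|\lesssim|Q_{\mathcal T}|\prod_i\delta_i^{\beta_i}$. Here $\beta_1=\beta_2=\theta/2$ and $\beta_3=\theta/2+(1-\theta)(1-\varepsilon)$. For small $\varepsilon$ we have $\beta_i>\alpha_i$ for all $i$.

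Now select cells recursively, starting with the unit square. Inside a selected cell $R$, select the maximal cells $Q$ with $\langle f_i\rangle_Q>6\langle f_i\rangle_R$ for some $i$. They cover at most half of $R$, and the uncovered parts of different selected cells are disjoint.

This divides the cells of generation less than $N$ into trees whose tops $R$ are selected and which satisfy $\delta_i\le6\langle f_i\rangle_R$. Let $M$ be the maximal operator over cells. By Hölder's and Doob's inequalities,
$$\Big|\int\Pi(f_1,f_2)f_3\Big|\lesssim\sum_R|R|\prod_i\langle f_i\rangle_R^{\beta_i}\lesssim\int\prod_i(Mf_i)^{\beta_i}\le\prod_i\|Mf_i\|_{\beta_i/\alpha_i}^{\beta_i}\lesssim\prod_i|G_i|^{\alpha_i}.\qquad∎$$

## 3. Proof of Theorem 4

### 3.1. Variation of the iterated sum

In the setting of Section 2, let $X_k=E_kf$, $Y_k=F_kg$, and
$$\mathbb A_{a,b}=\sum_{a\le k<b}(Y_k-Y_a)\Delta X_k=\sum_{a\le l<k<b}\Delta Y_l\,\Delta X_k\qquad(0\le a<b\le N).$$

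**Proposition 3.1.** If $\rho>2$, $1<p,q<\infty$ and $1/r=1/p+1/q$, then
$$\|[\mathbb A]_{\rho/2}\|_r\lesssim\|f\|_p\|g\|_q.$$

*Proof.* The operator is bi-sublinear, so by interpolation we may take $f=\mathbf 1_{G_1}$ and $g=\mathbf 1_{G_2}$. We reparametrize each martingale by its own conditional variance and then apply Kolmogorov's chaining in two parameters.

Put
$$s_k=\sum_{l<k}E_l|\Delta X_l|^2,\qquad t_k=\sum_{l<k}F_l|\Delta Y_l|^2 .$$
Each interval in the $x$-filtration has $2^d$ children of equal length. Hence $|\Delta X_k|^2\lesssim\Delta s_k\lesssim(E_k|\Delta X_k|)^2$. The Fefferman–Stein and Burkholder inequalities give $\|s_N^{1/2}\|_{\tilde p}\lesssim\|f\|_{\tilde p}$ for all $1<\tilde p<\infty$, and likewise for $t_N$.

For $i,j\in\mathbb Z$ let $U_i=\{s_N>4^i\}$ and $V_j=\{t_N>4^j\}$. Chebyshev's inequality, with exponents on either side of $p$ and of $q$, gives an $\varepsilon>0$ such that
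$$2^i|U_i|^{1/p}\lesssim2^{-\varepsilon|i|}|G_1|^{1/p},\qquad2^j|V_j|^{1/q}\lesssim2^{-\varepsilon|j|}|G_2|^{1/q}.\tag{3.1}$$

For intervals $\alpha,\beta\subset[0,\infty)$ define
$$f^\alpha=\sum_k\frac{|\alpha\cap[s_k,s_{k+1})|}{\Delta s_k}\Delta X_k,\qquad g^\beta=\sum_l\frac{|\beta\cap[t_l,t_{l+1})|}{\Delta t_l}\Delta Y_l .$$
Terms with zero denominator are omitted; the martingale difference vanishes there. The coefficient of $\Delta X_k$ is fixed by $E_k$, so $f^\alpha$ is a martingale transform of $f$. Its square function is $O(|\alpha|^{1/2})$ and vanishes where $s_N\le\inf\alpha$.

Let $\Omega_i=[4^i,4^{i+1})$. For $\alpha\subset\Omega_i$, $\beta\subset\Omega_j$ and $R>1$, Burkholder's inequality gives
$$\|f^\alpha\|_{2R}\lesssim|\alpha|^{1/2}|U_i|^{1/(2R)},\qquad\|g^\beta\|_{2R}\lesssim|\beta|^{1/2}|V_j|^{1/(2R)} .\tag{3.2}$$

Put $\Theta(\alpha,\beta)=\Pi(f^\alpha,g^\beta)$. At each point of the square, this is the integral over $\alpha\times\beta$ of the step function
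$$\sum_{l<k}\frac{\Delta X_k\,\Delta Y_l}{\Delta s_k\,\Delta t_l}\,\mathbf 1_{[s_k,s_{k+1})\times[t_l,t_{l+1})}.$$
So $\Theta$ is countably additive in each interval, and
$$\mathbb A_{a,b}=\Theta\big([s_a,s_b),[t_a,t_b)\big).\tag{3.3}$$

Let $\mathcal D_{i,m}$ be the partition of $\Omega_i$ into $2^m$ equal intervals, and set
$$C_{ij}=\sum_{m,m'\ge0}2^{(m+m')/\rho}\max_{\alpha\in\mathcal D_{i,m},\ \beta\in\mathcal D_{j,m'}}|\Theta(\alpha,\beta)| .$$
Choose $R$ with $1/R<1/2-1/\rho$ and $2R>\max(p,q)$. Bound each maximum by an $\ell^R$ sum. Proposition 2.3 and (3.2) give
$$\|C_{ij}\|_R\lesssim2^{i+j}(|U_i||V_j|)^{1/(2R)}\sum_{m,m'}2^{(m+m')(\frac1\rho+\frac1R-\frac12)}\lesssim2^{i+j}(|U_i||V_j|)^{1/(2R)} .$$
The function $C_{ij}$ vanishes outside $U_i\cap V_j$. By Hölder's inequality and (3.1),
$$\|C_{ij}\|_r\lesssim2^{i+j}|U_i|^{1/p}|V_j|^{1/q}\lesssim2^{-\varepsilon(|i|+|j|)}|G_1|^{1/p}|G_2|^{1/q}.\tag{3.4}$$

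Up to a null set, any interval $\alpha\subset\Omega_i$ is a disjoint union of members of the $\mathcal D_{i,m}$. At most two are needed for each $m$, and only those $m$ with $2^{-m}\le|\alpha|/|\Omega_i|$ occur. Thus, pointwise and for all $\alpha\subset\Omega_i$, $\beta\subset\Omega_j$,
$$|\Theta(\alpha,\beta)|\le4C_{ij}\Big(\frac{|\alpha|}{|\Omega_i|}\cdot\frac{|\beta|}{|\Omega_j|}\Big)^{1/\rho}.$$

Fix $k_0<\dots<k_L$. The intervals $\alpha_l=[s_{k_{l-1}},s_{k_l})$ are disjoint, and so are the intervals $\beta_l=[t_{k_{l-1}},t_{k_l})$. By Cauchy–Schwarz,
$$\sum_l|\Theta(\alpha_l\cap\Omega_i,\beta_l\cap\Omega_j)|^{\rho/2}\le(4C_{ij})^{\rho/2}.$$
By (3.3) and the triangle inequality in $\ell^{\rho/2}$, we get $[\mathbb A]_{\rho/2}\le4\sum_{i,j}C_{ij}$. Now sum (3.4), using $r$-th powers if $r<1$. ∎

### 3.2. From two functions to $n$ functions

We may assume $2<\rho<3$ and, by monotone convergence, restrict $k$ to a finite interval. Put $X^j_k=E^j_kf_j$, and for $j\ge2$ put
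$$\mathbb A^j_{a,b}=\sum_{a\le k<b}(X^j_k-X^j_a)\Delta X^1_k .$$
Let $v_j=\max_k|X^j_k|+[X^j]_\rho$. The inequalities of Doob and Lépingle [Le] give $\|v_j\|_{p_j}\lesssim\|f_j\|_{p_j}$.

Apply Proposition 3.1, rescaled, on each cell of the coarsest generation in the variables $(x_1,x_j)$. Hölder's inequality over these cells and over the remaining variables gives
$$\|[\mathbb A^j]_{\rho/2}\|_{p_1p_j/(p_1+p_j)}\lesssim\|f_1\|_{p_1}\|f_j\|_{p_j}.$$
Theorem 4 therefore follows from the pointwise inequality
$$[\Pi]_\rho\lesssim\prod_{j=1}^nv_j+\sum_{j=2}^n[\mathbb A^j]_{\rho/2}\prod_{l\ne1,j}v_l .\tag{3.5}$$

This inequality holds for arbitrary numerical sequences, by the argument of Young and Lyons [Ly], which we include. It is trivial if some $v_j=0$. By homogeneity we may assume that $v_j=1$ for $j\ge2$ and that the right side equals $1$.

Let $\omega(a,b)$ be the quantity $\sum_j[X^j]_\rho^\rho+\sum_{j\ge2}[\mathbb A^j]_{\rho/2}^{\rho/2}$, with all indices restricted to $[a,b]$. Then $\omega\lesssim1$ and $\omega(a,b)+\omega(b,c)\le\omega(a,c)$. Define
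$$W_k=\prod_{j\ge2}X^j_k,\qquad W^j_k=\prod_{l\ne1,j}X^l_k,\qquad\Xi_{a,b}=W_aX^1_{a,b}+\sum_{j\ge2}W^j_a\,\mathbb A^j_{a,b}.$$
Then $\Pi_{a,b}=\sum_{a\le k<b}\Xi_{k,k+1}$ and $|\Xi_{a,b}|\lesssim\omega(a,b)^{1/\rho}$.

The identity $\mathbb A^j_{a,c}=\mathbb A^j_{a,b}+\mathbb A^j_{b,c}+X^j_{a,b}X^1_{b,c}$ gives
$$\Xi_{a,b}+\Xi_{b,c}-\Xi_{a,c}=\Big(W_b-W_a-\sum_{j\ge2}W^j_aX^j_{a,b}\Big)X^1_{b,c}+\sum_{j\ge2}(W^j_b-W^j_a)\,\mathbb A^j_{b,c}.$$
The first bracket is a second-order Taylor remainder. So the right side is $O(\omega(a,c)^{3/\rho})$.

In any partition of $[a,b]$ into $m+1\ge2$ intervals, some two adjacent intervals have a union on which $\omega\le2\omega(a,b)/m$. Start from the partition into unit intervals and merge such pairs one at a time. This yields
$$|\Pi_{a,b}-\Xi_{a,b}|\lesssim\omega(a,b)^{3/\rho}\sum_{m\ge1}m^{-3/\rho}\lesssim\omega(a,b)^{1/\rho}.$$
Hence $|\Pi_{a,b}|^\rho\lesssim\omega(a,b)$, and superadditivity gives (3.5). This proves Theorem 4. ∎

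## 4. Decomposition of the singular integral

Until the end of Section 5, the $f_j$ are simple functions supported on sets of finite measure. Let
$$\Sigma_k=\{t:2^{-k-1}<|t|\le2^{-k}\}.$$
By monotone convergence we may restrict $t$ to finitely many consecutive shells $\Sigma_k$. No constant will depend on their number.

### 4.1. Transference

We use Calderón's transference principle [Ca]. The *model* is $\Omega=\mathbb R^n$ with $T_j^sx=x+se_j$. Suppose a quantity is computed at $x$ by a fixed rule from the orbit segments $s\mapsto f_j(T_j^sx)$, $|s|\le R_0$. Then a bound with Hölder scaling in the model implies the same bound for all commuting flows.

To see this, apply the model bound to the functions
$$s\mapsto f_j(T_1^{s_1}\cdots T_n^{s_n}x)\,\mathbf 1_{|s|_\infty\le R+R_0},$$
and keep the output on $|s|_\infty\le R$. Raise to the power $r$, integrate in $x$, use Hölder's inequality, and let $R\to\infty$.

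The argument allows $\ell^2$-valued inputs. If only parallel flows are involved, its one-parameter version reduces matters to translations on $\mathbb R$. In particular, the maximal operator
$$M_jf(x)=\sup_{R>0}\frac1{2R}\int_{-R}^R|f(T_j^sx)|\,ds$$
satisfies the Hardy–Littlewood and Fefferman–Stein inequalities.

### 4.2. The expansion

Fix an even $\varphi\in C_c^\infty(\mathbb R)$ with integral $1$. Put $\varphi_l(s)=2^l\varphi(2^ls)$ and
$$P^j_lf(x)=\int f(T_j^sx)\varphi_l(s)\,ds .$$
For $t\in\Sigma_k$, define $D_j$ by
$$f_j(T_j^{\,t^{d_j}}x)=P^j_{d_jk}f_j(x)+D_j(x,t).$$
Expanding the product gives $H=\sum_{S\subset\{1,\dots,n\}}H^S$, where
$$H^S_{a,b}=\sum_k\ \prod_{j\notin S}P^j_{d_jk}f_j\int_{t\in\Sigma_k,\ a<|t|\le b}\ \prod_{j\in S}D_j(\cdot,t)\,\frac{dt}t .$$
Since $1/t$ is odd, $H^\emptyset=0$.

### 4.3. The terms with $|S|=1$

We bound these terms for all $1<p_j<\infty$. By symmetry take $S=\{1\}$, and work in the model. By oddness we may replace $D_1$ by $f_1(x+t^{d_1}e_1)$. The term then vanishes if $d_1$ is even, so let $d_1$ be odd. Put
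$$U_\epsilon=\int_{|s|>\epsilon}f_1(x+se_1)\frac{ds}s,\qquad\tilde X^1_k=U_{2^{-d_1k}},\qquad\tilde X^j_k=P^j_{d_jk}f_j\ \ (j\ge2),$$
and $\tilde W_k=\prod_{j\ge2}\tilde X^j_k$.

Substitute $s=t^{d_1}$, and split each interval $(a,b]$ into whole shells and at most two partial shells. This gives
$$[H^{\{1\}}]_\rho\lesssim[\tilde\Pi]_\rho+[U]_\rho\prod_{j\ge2}M_jf_j,\qquad\tilde\Pi_{a,b}=\sum_{a\le k<b}\tilde W_k\,\Delta\tilde X^1_k .$$
The last product is controlled by the variational bound for the Hilbert transform [CJRW]: $\|[U]_\rho\|_p\lesssim\|f_1\|_p$ for $\rho>2$ and $1<p<\infty$.

As in [K], we compare $\tilde\Pi$ with a dyadic paraproduct. We use the inequality of Jones, Seeger and Wright [JSW]:
$$\Big\|\Big(\sum_k|P^j_{d_jk}g-E^j_kg|^2\Big)^{1/2}\Big\|_p\lesssim\|g\|_p\qquad(1<p<\infty).$$
Let $g_1=\mathrm{p.v.}\int f_1(x+se_1)\,ds/s$, and let $g_j=f_j$ for $j\ge2$. Put $X^j_k=E^j_kg_j$ and $\eta^j_k=\tilde X^j_k-X^j_k$.

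The difference $\tilde X^1_k-P^1_{d_1k}g_1$ is obtained by integrating $f_1$ against an $L^1$-normalized dilate of
$$s^{-1}\mathbf 1_{|s|>1}-\big(\varphi*\mathrm{p.v.}\tfrac1s\big)(s).$$
This kernel is odd, has bounded variation, and is $O((1+|s|)^{-2})$. Its Littlewood–Paley square function is therefore bounded on $L^p$. It follows that the functions
$$N_j=\sup_k|X^j_k|+\|\Delta X^j_k\|_{\ell^2_k}+\|\eta^j_k\|_{\ell^2_k}$$
satisfy $\|N_j\|_{p_j}\lesssim\|f_j\|_{p_j}$ for every $j$.

With $W_k=\prod_{j\ge2}X^j_k$, we have
$$\tilde W_k\Delta\tilde X^1_k=W_k\Delta X^1_k+(\tilde W_k-W_k)\Delta\tilde X^1_k-\eta^1_{k+1}\Delta W_k+\Delta(W\eta^1)_k .$$
By Cauchy–Schwarz, the second and third terms have $\ell^1_k$ norm $O(\prod_jN_j)$. The fourth telescopes, and $[W\eta^1]_\rho\le2\|W_k\eta^1_k\|_{\ell^2_k}\lesssim\prod_jN_j$. Thus
$$[\tilde\Pi]_\rho\lesssim[\Pi(g_1,\dots,g_n)]_\rho+\prod_jN_j ,$$
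and Theorem 4 gives the required bound.

## 5. The terms with $|S|\ge2$

### 5.1. A positive bilinear estimate

For $i\ne j$ and $G,G'\ge0$ put
$$Z_k(G,G')(x)=\int_{\Sigma_0}G\big(T_i^{(2^{-k}t)^{d_i}}x\big)\,G'\big(T_j^{(2^{-k}t)^{d_j}}x\big)\,dt .$$

**Lemma 5.1.** If $1/\tau_{ij}<p<2$, then
$$\Big\|\sum_kZ_k(G_k,G_k')\Big\|_{p/2}\lesssim\|(G_k)\|_{L^p(\ell^2)}\|(G'_k)\|_{L^p(\ell^2)} .$$

*Proof.* We use a classical inequality (see [Bu]). If $\mathbb E_k$ are the conditional expectations of an increasing filtration, $z_k\ge0$ and $0<r<1$, then
$$\Big\|\sum_kz_k\Big\|_r\lesssim\Big\|\sum_k\mathbb E_kz_k\Big\|_r .\tag{5.1}$$
Indeed, let $\sigma_k=\sum_{l\le k}\mathbb E_lz_l$, and let $\sigma$ be the full sum. Then $\int\sum_kz_k\mathbf 1_{\sigma_k\le\lambda}\le\int\min(\sigma,\lambda)$. Hence $\int\min(\sum_kz_k,\lambda)\le2\int\min(\sigma,\lambda)$. Integrating against $\lambda^{r-2}d\lambda$ gives (5.1).

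*General flows, $p>3/2$.* By transference we work in the model $\mathbb R^2$. The curve $(t^{d_i},-t^{d_j})$ has nonvanishing curvature on the closure of $\Sigma_0$. Averaging along it therefore maps $L^{3/2}$ to $L^3$ [Li], which means that
$$\|Z_0(G,G')\|_1\lesssim\|G\|_{3/2}\|G'\|_{3/2}.$$
Localizing and rescaling, we obtain
$$E^i_kE^j_kZ_k(G,G')\lesssim\big(M_iM_jG^{3/2}\big)^{2/3}\big(M_iM_jG'^{\,3/2}\big)^{2/3}.$$
Now use (5.1), Cauchy–Schwarz, and the Fefferman–Stein inequality on $L^{2p/3}(\ell^{4/3})$.

*Parallel flows, $p>1$.* By transference we work on $\mathbb R$, where
$$Z_k(G,G')(x)=\int_{\Sigma_0}G(x+\lambda_kt^{d_i})G'(x+\mu_kt^{d_j})\,dt,\qquad\lambda_k=2^{-kd_i},\quad\mu_k=c2^{-kd_j}.$$
Let $\ell_k$ be the least power of $2$ that is at least $\max(\lambda_k,|\mu_k|)$. Let $\mathbb E_k$ average over dyadic intervals of length $\ell_k$, and put $\gamma_k(t)=\mu_kt^{d_j}-\lambda_kt^{d_i}$.

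Unless $|\mu_k|\sim\lambda_k$, we have $|\gamma_k'|\sim\ell_k$ on $\Sigma_0$. A change of variables then gives $\mathbb E_kZ_k(G,G')\lesssim MG\cdot MG'$, where $M$ is the Hardy–Littlewood maximal operator. These $k$ are handled by (5.1) and the Fefferman–Stein inequality.

Only $O(1)$ values of $k$ remain, uniformly in $c$. We treat each by splitting according to the size of the Jacobian, as in [LX, GLZ]. Rescale so that $\lambda_k=1$ and $|\mu_k|\sim1$. On each component of $\Sigma_0$, the derivative of $t^{1-d_i}\gamma_k'(t)$ has size $\sim1$. Hence $|\gamma_k'(t)|\gtrsim|t-t_0|$ there, for some $t_0$ in the closure of that component.

Split the component into intervals $J$ on which $|t-t_0|\sim2^{-l}$, with $O(1)$ intervals for each $l\ge0$. Let $Z^J$ be the part of $Z_k$ with $t\in J$. If $|I|=2^{-l}$, a change of variables gives
$$\int_IZ^J(G,G')\lesssim2^l\int_{I'}G\int_{I''}G',$$
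where $I',I''$ are translates of a fixed dilate of $I$ by amounts depending only on $J$.

Apply Cauchy–Schwarz on each $I$, and then over a partition of $\mathbb R$ into such intervals. This yields $\|Z^J(G,G')\|_{1/2}\lesssim\|G\|_1\|G'\|_1$. By Hölder's inequality, $Z^J(G,G')\le|J|^{1-1/p}Z^J(G^p,G'^p)^{1/p}$. Therefore
$$\|Z^J(G,G')\|_{p/2}\lesssim2^{-l(1-1/p)}\|G\|_p\|G'\|_p ,$$
and the $(p/2)$-th powers of these bounds are summable. ∎

### 5.2. Frequency decomposition

Fix $S$ with $|S|\ge2$. For $m\ge1$ put $R^j_{k,m}=P^j_{d_jk+m}-P^j_{d_jk+m-1}$. Define $R^j_{k,0}$ like $P^j_{d_jk}$, but with $\varphi'$ in place of $\varphi$. All these kernels have mean zero, so, uniformly in $m$,
$$\|(R^j_{k,m}f)_k\|_{L^p(\ell^2)}\lesssim\|f\|_p\qquad(1<p<\infty).\tag{5.2}$$

For $t\in\Sigma_0$ and $\sigma=(2^{-k}t)^{d_j}$, set
$$\begin{aligned}D^j_{k,m}(x,t)&=R^j_{k,m}f_j(T_j^\sigma x)\qquad(m\ge1),\\D^j_{k,0}(x,t)&=P^j_{d_jk}f_j(T_j^\sigma x)-P^j_{d_jk}f_j(x)=-t^{d_j}\int_0^1R^j_{k,0}f_j(T_j^{\theta\sigma}x)\,d\theta .\end{aligned}\tag{5.3}$$
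Then $D_j(x,2^{-k}t)=\sum_{m\ge0}D^j_{k,m}(x,t)$, with bounded convergence for almost every $t$. For all $m\ge0$ and $1<p<\infty$ we have
$$|D^j_{k,m}(x,t)|\lesssim(M_jR^j_{k,m}f_j)(T_j^\sigma x),\qquad|D^j_{k,m}|\lesssim\|f_j\|_\infty,\tag{5.4}$$
$$\sup_{t\in\Sigma_0}\|(D^j_{k,m}(\cdot,t))_k\|_{L^p(\ell^2)}\lesssim(1+m)\|f_j\|_p .\tag{5.5}$$

The bounds (5.4) are immediate from (5.3). Estimate (5.5) is the standard shifted square function bound. In the model, the kernels have the form $2^l\psi(2^ls-y)$, where $|y|\le2^m$ is independent of $k$, and $\psi$ is a mean-zero test function from a bounded family. The associated $\ell^2$-valued operator is bounded on $L^2$ by Plancherel. In Hörmander's condition with increment $u$, the $l$-th kernel contributes $O(\min(1,2^l|u|))$, and contributes nothing once $2^l|u|>|y|+C$. So the Hörmander constant is $O(1+m)$.

For $\mathbf m=(m_j)_{j\in S}$ put $|\mathbf m|=\max_jm_j$ and $\Phi_k=\prod_{j\in S}D^j_{k,m_j}$. Let $H^{S,\mathbf m}$ be the corresponding part of $H^S$. Then
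$$[H^S]_\rho\le\sum_{\mathbf m}[H^{S,\mathbf m}]_2.$$

Partition $(1/2,1]$ into $\nu$ equal intervals $J$, with $\nu$ to be chosen, and define
$$\mathcal E=\sum_k\int_{\Sigma_0}|\Phi_k|\,dt,\qquad\mathcal L_J=\sum_k\Big|\int_{|t|\in J}\Phi_k\frac{dt}t\Big|,\qquad\mathcal S=\Big(\sum_{k,J}\Big(\int_{|t|\in J}|\Phi_k|\,dt\Big)^2\Big)^{1/2}.$$
Clearly $\mathcal L_J\le2\mathcal E$ and $\mathcal S\le\mathcal E$. Every interval $(a,b]$ consists of whole intervals $2^{-k}J$ and at most two partial ones. Hence
$$[H^{S,\mathbf m}]_2\lesssim\Big(\sum_J\mathcal L_J+\mathcal S\Big)\prod_{j\notin S}M_jf_j .\tag{5.6}$$

Projection onto the coordinates in $S$ is an open map, and it sends $\mathcal P$ into the polytope defined by the flows $(T_j)_{j\in S}$. So it sends interior points to interior points. By Hölder's inequality we may therefore assume $S=\{1,\dots,n\}$ from now on.

**Lemma 5.2.** There is $\varepsilon>0$ such that:

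(a) $\|\mathcal E\|_r\lesssim(1+|\mathbf m|)^2\prod_j\|f_j\|_{p_j}$ throughout the interior of $\mathcal P$;

(b) $\|\mathcal S\|_2\lesssim\nu^{-1/2}(1+|\mathbf m|)^n\prod_j\|f_j\|_{2n}$;

(c) $\|\mathcal L_J\|_1\lesssim2^{-\varepsilon|\mathbf m|}\prod_j\|f_j\|_n$, uniformly in $J$.

*Proof.* (a) Fix $i\ne j$ and take $p_l=\infty$ for $l\ne i,j$. The other factors are then bounded by (5.4). We consider two families of exponents.

- If $1<p_i,p_j<\infty$ and $r\ge1$, the bound follows from Minkowski's inequality in $t$, Cauchy–Schwarz in $k$, and (5.5).
- If $p_i=p_j\in(1/\tau_{ij},2)$, it follows from (5.4), Lemma 5.1, the Fefferman–Stein inequality and (5.2).

The convex hull of these points, over all pairs $i\neq j$, has closure $\mathcal P$. So it contains the interior of $\mathcal P$, and interpolation proves (a).

(b) By Cauchy–Schwarz,
$$\mathcal S^2\le\nu^{-1}\int_{\Sigma_0}\prod_j\sum_k|D^j_{k,m_j}|^2\,dt .$$
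Apply Hölder's inequality and (5.5).

(c) Work in the model. Let $\theta_1=1$, let $\theta_2,\dots,\theta_n>0$, and let $D$ be an integer with $0\le D\le\sum_jd_j$. If $\lambda\ge1$ and $\widehat{g_1}$ vanishes for $|\xi_1|\le\lambda2^{d_1k}$, we claim that
$$\Big\|\int_{|t|\in J}\prod_jg_j\big(x+\theta_j(2^{-k}t)^{d_j}e_j\big)\,t^{D-1}dt\Big\|_1\lesssim\lambda^{-c}\prod_j\|g_j\|_n .\tag{5.7}$$
For the unweighted integral $\int_0^u$ with $1/2\le|u|\le1$, this is (S) after the substitutions $t=ut'$ and $x_j=\theta_j(2^{-k}u)^{d_j}x_j'$. Integration by parts in $t$ then gives (5.7). Without the frequency hypothesis, (5.7) holds with $\lambda^{-c}$ replaced by $1$, by Hölder's inequality.

By (5.3), $\int_{|t|\in J}\Phi_k\,dt/t$ is, up to sign, an average of the integrals in (5.7) with $g_j=R^j_{k,m_j}f_j$. Here $\theta_j=1$ whenever $m_j\ge1$. Since $n\ge2$, (5.2) gives
$$\sum_k\|R^j_{k,m_j}f_j\|_n^n\lesssim\|f_j\|_n^n .\tag{5.8}$$
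If $\mathbf m=0$, Hölder's inequality and (5.8) prove (c). Otherwise we may assume by symmetry that $m_1=|\mathbf m|=:m\ge1$.

Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ on $[-1,1]$. Write $R^1_{k,m}f_1=g_k'+g_k''$, where $g_k''$ is obtained by applying the multiplier $\chi(2^{-d_1k-m/2}\xi_1)$. Then $\|g_k'\|_n\lesssim\|R^1_{k,m}f_1\|_n$, and (5.7) applies to $g_k'$ with $\lambda=2^{m/2}$.

The symbol of $R^1_{k,m}$ is $O(2^{-d_1k-m}|\xi_1|)$. Plancherel's theorem therefore gives $\sum_k\|g_k''\|_2^2\lesssim2^{-m}\|f_1\|_2^2$. Also $\sup_k\|g_k''\|_\infty\lesssim\|f_1\|_\infty$. By interpolation,
$$\sum_k\|g_k''\|_n^n\lesssim2^{-m}\|f_1\|_n^n .$$
Hölder's inequality in $k$ and (5.8) now give
$$\|\mathcal L_J\|_1\lesssim(2^{-cm/2}+2^{-m/n})\prod_j\|f_j\|_n .\qquad∎$$

### 5.3. End of the proof of Theorem 1

Fix an interior point of $\mathcal P$. It lies on an open segment joining the exponent point of (b) to another interior point, and likewise for (c). Interpolating with (a) gives, for some $\varepsilon>0$,
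$$\|\mathcal L_J\|_r\lesssim2^{-\varepsilon|\mathbf m|}\prod_j\|f_j\|_{p_j},\qquad\|\mathcal S\|_r\lesssim\nu^{-\varepsilon}(1+|\mathbf m|)^n\prod_j\|f_j\|_{p_j}.$$
Since $r>1/2$, we have $\|\sum_J\mathcal L_J\|_r\le\nu^2\max_J\|\mathcal L_J\|_r$. Choose $\nu=\lceil2^{\varepsilon|\mathbf m|/4}\rceil$. The $L^r$ norm of (5.6) then decays exponentially in $|\mathbf m|$, so we can sum over $\mathbf m$. Together with Section 4, this proves Theorem 1 for simple functions.

For general $f_j\in L^{p_j}$, consider the positive single-shell operator
$$\int_{\Sigma_k}\prod_j|f_j(T_j^{\,t^{d_j}}x)|\,\frac{dt}{|t|}.$$
It is bounded throughout the interior of $\mathcal P$, by Minkowski's inequality, Lemma 5.1 and interpolation, as in Lemma 5.2(a). So for almost every $x$ all truncated integrals converge absolutely. Approximate each $f_j$ pointwise by simple functions dominated by $|f_j|$. Dominated convergence and Fatou's lemma give the variation bound.

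The variation dominates $\sup_{a<b}|H_{a,b}|$, and its finiteness gives the Cauchy criterion as $a\to0$ and $b\to\infty$. Convergence in $L^r$ follows by dominated convergence. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Put $\alpha_j=1/p_j$ and $\sigma=1/r$. The hypotheses define an open set. It therefore suffices to show that $\alpha$ lies in $\operatorname{conv}\{0,e_j,\frac23(e_i+e_j)\}$, which is contained in $\mathcal P$. This is clear if $\sigma\le1$.

Let $1<\sigma<4/3$ and put $\delta=2(\sigma-1)$. We claim that $\sum_j\min(\alpha_j,\delta)\ge2\delta$.

- If at least two coordinates are $\ge\delta$, this is obvious.
- If exactly one coordinate $\alpha_j$ is $\ge\delta$, it follows from $\alpha_j+\sigma<2$.
- If none is, it follows from $\sigma<4/3$.

So there is $\beta\in[0,1]^n$ with $\sum_j\beta_j=2$ and $\delta\beta\le\alpha$ coordinatewise. Such a $\beta$ is a convex combination of the vectors $e_i+e_j$. Put $\theta=3\delta/2\in(0,1)$. The vector $\alpha-\theta\cdot\frac23\beta$ is nonnegative and has coordinate sum $\sigma-2\delta=1-\theta$. This gives the required convex combination. ∎

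**Proof of Corollary 3.** The flows $T_j^sx=x+c_js$ are pairwise parallel, so
$$\mathcal P=\Big\{\alpha\in[0,1]^n:\sum_j\alpha_j\le2\Big\}.$$
This settles the case $\Lambda=\emptyset$.

In general we encode the modulations as extra functions, as in [CDR]. The variation is lower semicontinuous in $\lambda$. By monotone convergence we may therefore restrict $\lambda$ to a finite set of rational vectors, with common denominator $q$. Choose a measurable maximizer $\lambda(x)$, and let $V(x)$ be the maximum.

Take $\Omega=\mathbb R\times(\mathbb R/2\pi q\mathbb Z)^\Lambda$, with probability measure on the torus. The first $n$ flows translate $x$ by $c_js$. For each $l\in\Lambda$ add the flow that translates $z_l$ by $s$, with degree $l$ and input $w(x)e^{i\lambda_l(x)z_l}$, where $w\ge0$. The variation in Theorem 1 for this enlarged system equals $w^{|\Lambda|}V$.

For small $\eta>0$, the point $(1/p_1,\dots,1/p_n,\eta,\dots,\eta)$ is interior to the enlarged polytope. With $1/\tilde r=1/r+\eta|\Lambda|$, Theorem 1 gives
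$$\|w^{|\Lambda|}V\|_{\tilde r}\lesssim\|w\|_{1/\eta}^{|\Lambda|}\prod_{j=1}^n\|f_j\|_{p_j}.$$
Take $w=V_0^{r\eta}$, where $0\le V_0\le V$ is bounded and has bounded support. Then
$$\|V_0\|_r^{1+r\eta|\Lambda|}\lesssim\|V_0\|_r^{r\eta|\Lambda|}\prod_j\|f_j\|_{p_j}.$$
Divide, and let $V_0\uparrow V$. ∎
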